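\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Irl}{\operatorname{Irr}_{\ell'}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Syl}{\operatorname{Syl}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\NN}{\mathrm N}
\newcommand{\Cent}{\mathrm C}
\newcommand{\Z}{\mathrm Z}
\newcommand{\Cl}{\mathfrak{Cl}}
\newcommand{\w}{\widetilde}
\newcommand{\ov}{\overline}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
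\newcommand{\bS}{\mathbf S}
\newcommand{\bT}{\mathbf T}
\newcommand{\FF}{\mathbb F}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\la}{\lambda}

\title[The Isaacs--Navarro congruences]{On the Isaacs--Navarro conjecture on character degrees modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Isaacs and Navarro conjectured in 2002 that McKay's equality for a prime $\ell$ remains true when characters are counted according to their degree modulo $\ell$, up to sign. We prove this for all finite groups and all primes $\ell\neq 5,7$. For $\ell=5$ and $\ell=7$ we prove it for the groups that involve none of four, respectively three, specified simple groups, and we reduce the general case to a finite list of groups.
\end{abstract}

\maketitle

\section{Introduction}

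In \cite{CS26} Cabanes and Sp\"ath completed the proof of the McKay Conjecture, by way of the inductive condition of \cite{IMN}. Isaacs and Navarro had predicted in \cite[Conjecture A]{IN} that a Sylow normalizer determines more than the number of characters of degree prime to $\ell$. For a finite group $X$ and an integer $k$ prime to $\ell$, let $m_k(X)$ be the number of $\chi\in\Irr(X)$ with $\chi(1)\equiv\pm k \bmod \ell$. Their conjecture is that $m_k(X)=m_k(\NN_X(P))$ for $P\in\Syl_\ell(X)$. For $\ell\leq 3$ this is McKay's equality.

The conjecture was proved in \cite{IN} for $\ell$-solvable groups, for cyclic $P$ and for the sporadic simple groups. It is also known for symmetric and alternating groups and their covers \cite{Fong,Nath,Gramain}, and when $P$ is a trivial intersection subgroup \cite{AE}. For groups of Lie type, Malle obtained the congruences for the bijections of \cite{Ma07}, and he studied their inductive version for abelian Sylow subgroups in \cite{Ma14}. A reduction to simple groups is due to Sp\"ath \cite{S13}. A different conjecture from \cite{IN}, on Galois automorphisms, was proved by Ruhstorfer and Schaeffer Fry \cite{RS}. To our knowledge, there was no prime $\ell\geq5$ for which the conjecture on degrees was known for all finite groups. Our main result (see also Theorem~\ref{simple}) is the following.

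\begin{theorem}\label{main}
Let $X$ be a finite group, $\ell$ a prime and $P\in\Syl_\ell(X)$. If $\ell=5$, assume that none of $HS$, $Ru$, $G_2(4)$, $F_4(2)$ is a subquotient of $X$. If $\ell=7$, assume the same of $He$, $O'N$, $F_4(2)$. Then
\[ m_k(X)=m_k(\NN_X(P))\quad\text{for every integer $k$ prime to $\ell$.}\]
In particular the Isaacs--Navarro Conjecture holds for all finite groups when $\ell\geq 11$.
\end{theorem}

For $\ell\in\{5,7\}$ this falls short of the full conjecture. What is missing is a finite computation with the character degrees of covers and extensions of eleven simple groups (Proposition~\ref{rest}). We have not carried out that computation.

From the work of Cabanes and Sp\"ath on blocks of maximal defect in type $\mathsf A$ \cite{CS15} we take the fact that Brauer correspondence amounts to a congruence between character values, with a constant $\epsilon_\chi$ given by the degrees \cite[2.3]{CS15}. The conjecture asks for $\epsilon_\chi=\pm1$. In Section~\ref{sec2} we use that congruence to compute $\epsilon_\chi^2$, and we prove the reduction in the form needed here. Section~\ref{sec3} deals with outer automorphism groups of order two. For groups of Lie type, our approach is to keep the bijection already built for the inductive McKay condition, to check the additional invariant in the group with connected centre, and to bring it down through the criterion of \cite{S12}, as is done for blocks in \cite[4.1]{CS15}. Section~\ref{sec4} gives this descent for degrees. It requires a congruence for characters whose degrees may be divisible by $\ell$, which we prove in Section~\ref{sec5}. The simple groups are reviewed in Section~\ref{sec6}.

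\section{An inductive condition for the congruences}\label{sec2}

After fixing notation, we give a test for the congruence of two degrees in Brauer corresponding blocks (Proposition~\ref{eps}). We then state the inductive condition and show that it implies a relative form of the conjecture (Proposition~\ref{red}).

\subsection{Notations}
We follow \cite{Isa}, \cite{N98} and \cite{N18}. Stabilizers are denoted by subscripts. For $Z\lhd X$ and $\la\in\Irr(Z)$, we write $\Irl(X\mid\la)$ for the set of irreducible characters of $X$ above $\la$ with degree prime to $\ell$. The set of $\ell$-regular elements of $X$ is $X_{\ell'}$, and $a\mapsto a^*$ is reduction modulo a fixed maximal ideal above $\ell$ in the ring of algebraic integers.

For non-zero rational numbers $a$, $b$ we write
\[ a\sim b\quad\text{if $a/b$ is an $\ell$-adic unit congruent to $\pm1$ modulo $\ell$.}\]
This equivalence relation is compatible with products and quotients. Note that $a$ and $b$ may be divisible by $\ell$. For two sets of characters we write $\mathcal A\sim\mathcal B$ if there is a bijection $\chi\mapsto\chi'$ from $\mathcal A$ to $\mathcal B$ with $\chi(1)\sim\chi'(1)$. The conjecture then reads $\Irl(X)\sim\Irl(\NN_X(P))$. By Sylow's theorem,
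\begin{equation}\label{sylow}
|X:H|\equiv 1 \bmod \ell\quad\text{whenever }\NN_X(P)\leq H\leq X.
\end{equation}

The relation $(A,K,\theta)\geq_c(H,M,\theta')$ between character triples is that of \cite[10.14]{N18}. It means that $A=KH$, $M=K\cap H$, $\Cent_A(K)\leq H$, and that there are projective representations associated with $\theta$ and $\theta'$ whose factor sets agree on $H$ and whose scalars agree on $\Cent_A(K)$. It yields a bijection $\chi\mapsto\chi'$ from $\Irr(A\mid\theta)$ to $\Irr(H\mid\theta')$ with $\chi(1)/\theta(1)=\chi'(1)/\theta'(1)$.

\subsection{Degrees in blocks of maximal defect}
For a character $\chi$ of a finite group $Y$ we set
\[ c(\chi):=\frac1{|Y|}\sum_{y\in Y_{\ell'}}\chi(y)\chi(y^{-1}).\]
This is the squared norm of the orthogonal projection of $\chi$ on the span of the projective characters. Note that $|Y|c(\chi)$ is a rational integer.

\begin{prop}\label{eps}
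Let $P\in\Syl_\ell(Y)$ and $N:=\NN_Y(P)$. Assume that $\chi\in\Irl(Y)$ and $\psi\in\Irl(N)$ lie in Brauer corresponding blocks. If $c(\chi)=c(\psi)$, then $\chi(1)\sim\psi(1)$.
\end{prop}

\begin{proof}
Write $\Cent_Y(P)=\Z(P)\times K$, where $K$ is a normal $\ell'$-subgroup of $N$, and let $y\in K$. By Burnside's argument $\Cl_Y(y)\cap\Cent_Y(P)=\Cl_N(y)$. Hence $|\Cl_Y(y)|\equiv|\Cl_N(y)|\not\equiv0 \bmod\ell$, and the central characters of the two blocks take the same value on the two class sums \cite[4.14]{N98}. With $\epsilon_\chi:=\psi(1)^*/\chi(1)^*$ this gives, as in \cite[2.3]{CS15},
\[ \psi(y)^*=\epsilon_\chi\,\chi(y)^*\quad\text{for every }y\in K.\]
The group $P$ acts by conjugation on $Y_{\ell'}$ and on $N_{\ell'}$, and in both cases the set of fixed points is $K$. Therefore
\[ \bigl(|N|c(\psi)\bigr)^*=\sum_{y\in K}\psi(y)^*\psi(y^{-1})^*=\epsilon_\chi^2\,\bigl(|Y|c(\chi)\bigr)^*.\]
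By Clifford's theorem $\Res^N_K\psi$ is $e$ times a sum of $t$ distinct irreducible characters, with $et$ dividing $\psi(1)$. So the middle term is $(|K|e^2t)^*\neq0$. If $c(\chi)=c(\psi)$, then $|Y|c(\chi)\equiv|N|c(\psi)\bmod\ell$ by \eqref{sylow}, and we get $\epsilon_\chi^2=1$.
\end{proof}

The link between perfect isometries and congruences of degrees goes back to Brou\'e, see \cite{Broue} and \cite{IN}. We need it in the following form.

\begin{cor}\label{perfect}
Let $B$ be a block of $Y$ with defect group $P\in\Syl_\ell(Y)$, and $b$ its Brauer correspondent in $\NN_Y(P)$. If $B$ and $b$ are perfectly isometric, their sets of height zero characters satisfy $\Irr_0(B)\sim\Irr_0(b)$.
\end{cor}

\begin{proof}
A perfect isometry preserves heights and the span of the projective characters \cite[\S1]{Broue}. Hence it preserves $c$.
\end{proof}

\subsection{The inductive IN-condition}
The next definition and Proposition~\ref{red} are versions of the condition and the reduction in \cite{S13}. We include a proof, modelled on \cite[10.26]{N18}.

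\begin{defi}\label{iIN}
Let $G$ be a quasi-simple group with $\ell\mid|G/\Z(G)|$, let $P\in\Syl_\ell(G)$ and $\Gamma:=\Aut(G)_P$. We say that $G$ satisfies the {\bf inductive IN-condition} if there are a $\Gamma$-stable subgroup $M$ with $\NN_G(P)\leq M\lneq G$ and a $\Gamma$-equivariant bijection $\Omega\colon\Irl(G)\to\Irl(M)$ such that, for every $\chi\in\Irl(G)$,
\begin{enumerate}
\item[(a)] $(G\rtimes\Gamma_\chi,G,\chi)\geq_c(M\rtimes\Gamma_\chi,M,\Omega(\chi))$, and
\item[(b)] $\chi(1)\sim\Omega(\chi)(1)$.
\end{enumerate}
A non-abelian simple group is called {\bf IN-good} for $\ell$ if its universal covering group satisfies this condition.
\end{defi}

Without (b) this is the inductive McKay condition. Once $M$ is fixed, it suffices to construct $\Gamma_\nu$-equivariant bijections $\Irl(G\mid\nu)\to\Irl(M\mid\nu)$ with (a) and (b), for $\nu$ in a $\Gamma$-transversal of $\Irr(\Z(G))$. We then speak of the condition {\bf above $\nu$}. It can be checked in $G/\ker\nu$.

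\begin{lem}\label{lift}
Let $K\lhd X$, $H\leq X$ with $X=KH$, and $M:=K\cap H$. Let $\theta\mapsto\theta'$ be an $H$-equivariant bijection $\Irl(K)\to\Irl(M)$ with $(X_\theta,K,\theta)\geq_c(H_\theta,M,\theta')$ and $\theta(1)\sim\theta'(1)$ for every $\theta$. Then $\Irl(X\mid\la)\sim\Irl(H\mid\la)$ for every $Z\leq K\cap\Z(X)$ and $\la\in\Irr(Z)$.
\end{lem}

\begin{proof}
The bijection matches the $X$-orbits on $\Irl(K\mid\la)$ with the $H$-orbits on $\Irl(M\mid\la)$, and $|X:X_\theta|=|H:H_\theta|$. The relation $\geq_c$ and the Clifford correspondence thus give bijections $\chi\mapsto\chi'$ from $\Irr(X\mid\theta)$ to $\Irr(H\mid\theta')$ with $\chi(1)/\chi'(1)=\theta(1)/\theta'(1)\sim1$. We restrict them to characters of $\ell'$-degree and take the union over the orbits.
\end{proof}

\begin{prop}\label{red}
Let $Z\lhd X$, $P\in\Syl_\ell(X)$, and let $\la\in\Irl(Z)$ be $P$-invariant. Assume that every non-abelian simple subquotient of $X/Z$ of order divisible by $\ell$ is IN-good for $\ell$. Then
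\[\Irl(X\mid\la)\sim\Irl(Z\NN_X(P)\mid\la).\]
\end{prop}

\begin{proof}
Let $N:=\NN_X(P)$. We use induction on $|X:Z|$, the case $X=Z$ being trivial. By \eqref{sylow},
\[ |X:X_\la|\,/\,|ZN:ZN_\la|=|X:ZN|\,/\,|X_\la:ZN_\la|\sim1.\]
So the Clifford correspondence allows us to assume that $\la$ is $X$-invariant. Isomorphisms of character triples preserve the ratios $\chi(1)/\la(1)$, and $ZN/Z$ is a Sylow normalizer of $X/Z$. By \cite[11.28]{Isa} we may therefore assume $Z\leq\Z(X)$.

Let $L/Z$ be a minimal normal subgroup of $X/Z$. Every element of $\Irl(X\mid\la)$ or of $\Irl(LN\mid\la)$ lies above a $P$-invariant $\theta\in\Irl(L\mid\la)$, unique up to $N$-conjugacy \cite[9.3]{N18}. Induction applied to the pairs $(L,\theta)$ gives $\Irl(X\mid\la)\sim\Irl(LN\mid\la)$. If $LN\neq X$, we conclude by induction applied to $LN$. So let $X=LN$. If $L/Z$ is an $\ell$-group, then $X=N$ and there is nothing to prove.

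Assume that $L/Z$ is an $\ell'$-group. Then $L=Z_\ell\times K$ for an $\ell'$-group $K$, and $Z\leq KP\lhd X$. By \cite[5.13, 5.14]{NS} there is an $N$-equivariant bijection $\theta\mapsto\theta'$ from $\Irl(KP)$ to $\Irl(\Cent_K(P)\times P)$ that gives block isomorphic character triples. In particular $\geq_c$ holds, and $\theta$ and $\theta'$ lie in Brauer corresponding blocks. Both characters restrict irreducibly to the normal $\ell$-complement of their group, so $c(\theta)=1/|P|=c(\theta')$. Proposition~\ref{eps} gives $\theta(1)\sim\theta'(1)$, and Lemma~\ref{lift} applies with $H=N$.

Finally let $L/Z\cong S^r$ with $S$ non-abelian simple of order divisible by $\ell$, and let $Q:=P\cap L$. Take $M$ and $\Omega$ from Definition~\ref{iIN} for the universal covering group $G$ of $S$. The group $L$ is a central quotient of $G^r\times Z$. For a suitable choice of the epimorphism, the image $M_L$ of $M^r\times Z$ is $\NN_X(Q)$-stable with $\NN_L(Q)\leq M_L\lneq L$, and $\Omega\times\dots\times\Omega\times\mathrm{id}$ induces an $\NN_X(Q)$-equivariant bijection $\Irl(L)\to\Irl(M_L)$ satisfying $\geq_c$. This is the construction of \cite[3.1--3.4]{Rossi}, see also \cite[10.25]{N18}. Degrees are multiplicative, so this bijection preserves them up to $\sim$. Lemma~\ref{lift} now gives $\Irl(X\mid\la)\sim\Irl(H\mid\la)$ for $H:=M_L\NN_X(Q)$. Since $N\leq H\lneq X$, induction applied to $H$ finishes the proof.
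\end{proof}

\section{Clifford theory in index two}\label{sec3}

Most earlier results on the conjecture are numerical. The following lemma turns them into equivariant statements when at most one non-trivial outer automorphism is involved.

\begin{lem}\label{two}
Let $G$ and $P$ be as in Definition~\ref{iIN}, with $\ell\nmid 2|\Z(G)|$. Let $\nu\in\Irr(\Z(G))$ with $|\Out(G)_\nu|\leq2$, and regard $P$ as a subgroup of $\ov G:=G/\ker\nu$. Let $A$ be a group containing $\ov G$ with index $|\Out(G)_\nu|$ and inducing $\Aut(G)_\nu$ on it. Assume
\begin{equation}\label{num}
\Irl(Y\mid\nu)\sim\Irl(\NN_Y(P)\mid\nu)\quad\text{for }Y\in\{\ov G,A\}.
\end{equation}
Then the inductive IN-condition holds above $\nu$ with $M=\NN_G(P)$.
\end{lem}

\begin{proof}
We first find an $\NN_A(P)$-equivariant bijection $\Irl(\ov G\mid\nu)\to\Irl(\NN_{\ov G}(P)\mid\nu)$ that preserves degrees up to $\sim$. For this we may assume $|A:\ov G|=2$. For $u\in\FF_\ell^\times/\{\pm1\}$ and $i\in\{1,2\}$, count the orbits of length $i$ consisting of characters with degree in the class $u$. Let $a_i(u)$ be this number for the first set minus this number for the second.

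An invariant character has two extensions, while an orbit of length two lies below a single character, of twice the degree. So the two instances of \eqref{num} say that
\[ a_1(u)+2a_2(u)=0\quad\text{and}\quad 2a_1(u)+a_2(u/2)=0 .\]
Hence $a_2(u/2)=4a_2(u)$ for all $u$. Summing absolute values over $u$ gives $a_2=0$, and then $a_1=0$. The bijection exists.

Let $\chi$ and $\chi'$ correspond under it. They extend to $A_\chi$ and $\NN_A(P)_\chi$, and both lie above the character $\nu$ of $\Cent_A(\ov G)=\Z(\ov G)$. Thus $(A_\chi,\ov G,\chi)\geq_c(\NN_A(P)_\chi,\NN_{\ov G}(P),\chi')$. This relation depends only on the automorphisms induced by the overgroup \cite[10.18]{N18}, so Definition~\ref{iIN}(a) follows.
\end{proof}

\section{A criterion with a congruence condition}\label{sec4}

We now add degrees to the criterion \cite[2.12]{S12}, in the way blocks are added to it in \cite[4.1]{CS15}. Assumptions (i)--(iv) below are those of \cite{S12}. They are stated there for universal covering groups, but universality is not used in the construction of the bijection; see also \cite[\S2]{CS26}.

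\begin{theorem}\label{crit}
Let $G$, $P$ and $\Gamma$ be as in Definition~\ref{iIN}, and let $M$ be $\Gamma$-stable with $\NN_G(P)\leq M\lneq G$. Let $G\leq\w G$ with $G\lhd\w G\rtimes E$. Set $\w M:=M\NN_{\w G}(P)$, $\cG:=\Irr(\w G\mid\Irl(G))$ and $\cM:=\Irr(\w M\mid\Irl(M))$. Assume the following.
\begin{enumerate}
\item[(i)] The group $\w G/G$ is abelian, $\Cent_{\w GE}(G)=\Z(\w G)$, and $\w GE$ induces $\Aut(G)$. The elements of $\Irl(G)$ and $\Irl(M)$ extend to their stabilizers in $\w G$ and $\w M$, respectively.
\item[(ii)] There is an $\NN_{\w GE}(P)$-equivariant bijection $\w\Omega\colon\cG\to\cM$ that preserves the underlying character of $\Z(\w G)$ and satisfies $\w\Omega(\chi\mu)=\w\Omega(\chi)\Res^{\w G}_{\w M}\mu$ for all $\chi\in\cG$ and $\mu\in\Irr(\w G/G)$.
\item[(iii)] Every $\chi\in\cG$ lies above some $\chi_0\in\Irr(G)$ that satisfies $(\w GE)_{\chi_0}=\w G_{\chi_0}E_{\chi_0}$ and extends to $GE_{\chi_0}$.
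\item[(iv)] Every $\psi\in\cM$ lies above some $\psi_0\in\Irr(M)$ that extends to $M(GE)_{P,\psi_0}$ and for which $O:=G(\w GE)_{P,\psi_0}$ satisfies $O=(O\cap\w G)(O\cap E)$.
\item[(v)] One has $\chi(1)\sim\w\Omega(\chi)(1)$ for every $\chi\in\cG$.
\end{enumerate}
Then $G$ satisfies the inductive IN-condition with the subgroup $M$.
\end{theorem}

\begin{proof}
From (i)--(iv), the proof of \cite[2.12]{S12} produces a $\Gamma$-equivariant bijection $\Omega$ satisfying Definition~\ref{iIN}(a). Its construction is recalled in \cite[\S4.1]{CS15}. It has the property that every $\chi_0\in\Irl(G)$ lies below some $\chi\in\cG$ for which $\psi:=\w\Omega(\chi)$ lies above $\psi_0:=\Omega(\chi_0)$.

By (i), $\chi$ is induced from an extension of $\chi_0$ to $\w G_{\chi_0}$. By the Clifford correspondence and Gallagher's theorem, $\mu\in\Irr(\w G/G)$ satisfies $\chi\mu=\chi$ if and only if $\mu$ is trivial on $\w G_{\chi_0}$. The same argument applies to $\psi$, and restriction identifies $\Irr(\w G/G)$ with $\Irr(\w M/M)$. Using (ii) we obtain
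\[ \frac{\chi(1)}{\chi_0(1)}=|\{\mu\mid\chi\mu=\chi\}|=|\{\mu\mid\psi\mu=\psi\}|=\frac{\psi(1)}{\psi_0(1)}.\]
Hence $\chi_0(1)/\psi_0(1)=\chi(1)/\psi(1)\sim1$ by (v).
\end{proof}

The integer $\chi(1)/\chi_0(1)$ can be divisible by $\ell$, for instance when $G=\mathrm{SL}_\ell(q)$ and $\ell\mid q-1$. This is why (v) is a condition on the quotient of the two degrees and not on their residues.

\section{Properties of degrees in groups of Lie type}\label{sec5}

The aim of this section is to check assumption (v) of Theorem~\ref{crit} in non-defining characteristic.

Let $\bG$ be a simple simply connected group in characteristic $p$, with a Frobenius endomorphism $F$ defining an $\FF_q$-structure, such that $G:=\bG^F$ is quasi-simple. Let $\bG\leq\w\bG$ be a regular embedding, $\w G:=\w\bG^F$, and let $E$ be the group of field and graph automorphisms. Let $\ell\geq5$ be a prime divisor of $|G|$ different from $p$, and $d$ the order of $q$ modulo $\ell$. For a Sylow $\Phi_d$-torus $\bS$ of $(\bG,F)$ we set
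\[ M:=\NN_G(\bS),\qquad \w M:=\NN_{\w G}(\bS),\qquad\bL:=\Cent_{\w\bG}(\bS).\]
By \cite[5.14]{Ma07} there is $P\in\Syl_\ell(G)$ with $\NN_G(P)\leq M$. The group $\bL$ is a minimal $d$-split Levi subgroup of $\w\bG$, with relative Weyl group $W_{\w\bG}(\bL)=\w M/\bL^F$. Let $\bL^*\leq\w\bG^*$ be dual to $\bL\leq\w\bG$.

We recall the parameters of \cite[\S6]{CS17A}. Let $s\in\bL^{*F}$ be semisimple. Then $\bH:=\Cent_{\w\bG^*}(s)$ is connected, and $\bK:=\Cent_{\bL^*}(s)$ is a minimal $d$-split Levi subgroup of $\bH$. Let $\la$ be a unipotent character of $\bK^F$, let $W_\bH(\bK,\la)$ be its stabilizer in $W_\bH(\bK):=\NN_{\bH}(\bK)^F/\bK^F$, and let $\eta\in\Irr(W_\bH(\bK,\la))$. Two characters are attached to $(s,\la,\eta)$.
\begin{itemize}
\item Let $\gamma$ be the unipotent character of $\bH^F$ labelled by $\eta$ in the $d$-Harish-Chandra series of $(\bK,\la)$ \cite[3.2]{BMM}. Then $\psi^{(G)}(s,\la,\eta)\in\Irr(\w G)$ has Jordan decomposition $(s,\gamma)$.
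\item Let $\xi\in\Irr(\bL^F)$ have Jordan decomposition $(s,\la)$. Then $\w M_\xi/\bL^F\cong W_\bH(\bK,\la)$, and $\psi^{(M)}(s,\la,\eta):=\Ind_{\w M_\xi}^{\w M}(\Lambda(\xi)\eta)$ for a suitably chosen extension $\Lambda(\xi)$ of $\xi$ to $\w M_\xi$.
\end{itemize}

The proof of the McKay Conjecture establishes the following.

\begin{theorem}[Cabanes, Malle, Sp\"ath]\label{known}
Assume that $P$ is not cyclic. Then assumptions (i)--(iv) of Theorem~\ref{crit} hold. Every element of $\cG$ is of the form $\psi^{(G)}(s,\la,\eta)$, and $\w\Omega$ sends it to $\psi^{(M)}(s,\la,\eta)$.
\end{theorem}

The map $\w\Omega$ is constructed in \cite[\S6]{CS17A}, following \cite{Ma07}. The assumptions follow from the conditions $\mathbf A(\infty)$, $\mathbf A(d)$ and $\mathbf B(d)$, see \cite[2.4]{CS19}. These are proved in \cite{CS17A} for type $\mathsf A$, in \cite{CS17C} for type $\mathsf C$, in \cite{CS19} for types $\mathsf B$ and $\mathsf E$, and in \cite{MS16,S25,CS26} for type $\mathsf D$. The cases left aside in those papers have trivial centre and cyclic outer automorphism group. For them one takes $\w G=G$, and the statement is the equivariance proved in \cite{CS13}.

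To compare degrees, let $\zeta\in\ov\QQ_\ell$ be the root of unity of order prime to $\ell$ that is congruent to $q$. It has order $d$. Let $v$ be the valuation of $\ov\QQ_\ell$ with $v(\ell)=1$, so that $v(q-\zeta)\geq1$.

\begin{lem}\label{spec}
Let $0\neq f\in\ov\QQ_\ell(x)$ be a rational function whose zeros and poles in $\ov\QQ_\ell$ are $0$ or roots of unity different from $\zeta$. Then $v\bigl(f(q)/f(\zeta)-1\bigr)>0$.
\end{lem}

\begin{proof}
The conclusion is preserved by products and quotients and is clear for constants. So let $f=x-\omega$. We have $v(\zeta-\omega)=0$ unless $\omega/\zeta$ is a root of unity of order $\ell^i$ with $i\geq1$. In that case $v(\zeta-\omega)=1/(\ell^{i-1}(\ell-1))<1$. So $f(q)/f(\zeta)-1=(q-\zeta)/(\zeta-\omega)$ always has positive valuation.
\end{proof}

For characters of $\ell'$-degree the next statement is essentially the congruence in \cite[7.8]{Ma07}. Lemma~\ref{spec} removes the restriction on the degree.

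\begin{prop}\label{deg}
For every $(s,\la,\eta)$ as above, the characters $\chi:=\psi^{(G)}(s,\la,\eta)$ and $\psi:=\psi^{(M)}(s,\la,\eta)$ satisfy $\chi(1)\sim\psi(1)$.
\end{prop}

\begin{proof}
Let $D_\gamma$ and $D_\la$ be the degree polynomials of $\gamma$ and $\la$. Let $I_{\bH,\bK}$ be the part prime to $x$ of the quotient of the order polynomials of $\bH$ and $\bK$, so that $I_{\bH,\bK}(q)=|\bH^F:\bK^F|_{p'}$. Define $I_{\w\bG,\bL}$ in the same way. All roots of these four polynomials are $0$ or roots of unity. Since $\bK$ and $\bL$ are minimal $d$-split, the congruences modulo $\Phi_d$ of \cite[5.4, 5.24]{BMM} give
\begin{gather*}
I_{\w\bG,\bL}(\zeta)=\pm|W_{\w\bG}(\bL)|,\qquad I_{\bH,\bK}(\zeta)=\pm|W_\bH(\bK)|,\\
D_\gamma(\zeta)=\pm\,\eta(1)\,|W_\bH(\bK):W_\bH(\bK,\la)|\,D_\la(\zeta).
\end{gather*}
Moreover $D_\la(\zeta)\neq0$. Indeed $D_\la$ divides the order polynomial of $[\bK,\bK]$, a group with no non-trivial $\Phi_d$-torus. Hence Lemma~\ref{spec} applies to
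\[ f:=\frac{I_{\w\bG,\bL}\,D_\gamma}{I_{\bH,\bK}\,D_\la}.\]
The degree formula for Jordan decomposition reads
\[\chi(1)=|\w\bG^{*F}:\bH^F|_{p'}\,\gamma(1),\qquad \xi(1)=|\bL^{*F}:\bK^F|_{p'}\,\la(1).\]
Dual groups have the same order, so $f(q)=\chi(1)/\xi(1)$. On the other hand,
\[ f(\zeta)=\pm\,\eta(1)\,\frac{|W_{\w\bG}(\bL)|}{|W_\bH(\bK,\la)|}=\pm\,\eta(1)\,|\w M:\w M_\xi|=\pm\,\psi(1)/\xi(1).\]
Thus $\chi(1)/\psi(1)=\pm f(q)/f(\zeta)$, and Lemma~\ref{spec} gives the claim.
\end{proof}

\begin{prop}\label{lie}
Assume that $P$ is not cyclic. Then $G$ satisfies the inductive IN-condition with $M=\NN_G(\bS)$. The Ree groups ${}^2F_4(q^2)$ with $q^2=2^{2m+1}\geq8$ also satisfy the condition for every prime $\ell\geq5$ at which their Sylow subgroups are not cyclic.
\end{prop}

\begin{proof}
The first statement combines Theorem~\ref{crit}, Theorem~\ref{known} and Proposition~\ref{deg}.

For the Ree groups, $\ell$ divides $\Phi(q)$ for one of the polynomials $\Phi=x^2\pm1$, $x^2\pm\sqrt2x+1$, which takes the place of $\Phi_d$. The inductive McKay condition is proved in \cite{CS13} for the bijection of \cite[\S8]{Ma07}, which has the above description with $\w G=G$. The results of \cite{BMM} include this case, with polynomials over $\QQ(\sqrt2)$. Embed that field in $\ov\QQ_\ell$ and define $\zeta$ as before. Then $\Phi(\zeta)=0$, and $v(q-\zeta)\geq1$ since $\QQ_\ell(\sqrt2)$ is unramified over $\QQ_\ell$. The proofs of Lemma~\ref{spec} and Proposition~\ref{deg} therefore apply unchanged and give Definition~\ref{iIN}(b).
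\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec6}

We now go through the classification of finite simple groups. Let
\begin{align*}
\cE_5&:=\{HS,\ Ru,\ HN,\ Co_1,\ \mathbb B,\ G_2(4),\ F_4(2),\ {}^2E_6(2)\},\\
\cE_7&:=\{He,\ O'N,\ Fi_{24}',\ F_4(2),\ {}^2E_6(2)\},
\end{align*}
and $\cE_\ell:=\emptyset$ for all other primes. Theorem~\ref{main} will be deduced from the following.

\begin{theorem}\label{simple}
Every non-abelian simple group $S\notin\cE_\ell$ of order divisible by $\ell$ is IN-good for $\ell$.
\end{theorem}

For $\ell\leq3$, Definition~\ref{iIN}(b) is automatic and the statement follows from \cite[Theorem B]{CS26}. From now on $\ell\geq5$, the group $G$ is the universal covering group of $S$, and $P\in\Syl_\ell(G)$. Orders, multipliers, automorphisms and subgroups of individual groups are taken from \cite{Atlas}.

\subsection{Cyclic Sylow subgroups}\label{cyclic}
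Assume that $S$ has cyclic Sylow $\ell$-subgroups. Then $\ell\nmid|\Z(G)|$ and $P$ is cyclic. Let $B$ be a block of $G$ with defect group $P$, and $b$ its Brauer correspondent in $\NN_G(P)$. Koshitani and Sp\"ath prove the inductive Alperin--McKay condition for $B$ \cite[1.1]{KS}. The bijection $\Irr(B)\to\Irr(b)$ they construct maps non-exceptional characters to non-exceptional ones and exceptional characters to exceptional ones. Taken over all such $B$, these bijections give a map $\Omega$ satisfying Definition~\ref{iIN}(a).

The blocks $B$ and $b$ have the same inertial index $e$ and the same number $m=(|P|-1)/e$ of exceptional characters. In either block, the Brauer tree describes the class functions orthogonal to the projective characters. They are spanned by the differences of exceptional characters and by one signed sum of the $e$ non-exceptional characters and the mean of the exceptional ones. That sum has squared norm $e+1/m=|P|/m$. It follows that $c(\chi)=1-m/|P|$ if $\chi$ is non-exceptional, and $c(\chi)=e/|P|$ if $\chi$ is exceptional. So $\Omega$ preserves $c$, and Proposition~\ref{eps} shows that $S$ is IN-good.

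We assume from now on that the Sylow $\ell$-subgroups of $S$ are not cyclic. This excludes the groups of types ${}^2B_2$ and ${}^2G_2$.

\subsection{Alternating and sporadic groups}\label{spor}
Let $S$ be alternating, sporadic or the Tits group. An alternating group now has degree at least $10$. So $|\Out(S)|\leq2$ and $\ell\nmid|\Z(G)|$, and the groups $A$ of Lemma~\ref{two} exist. It suffices to check \eqref{num}. Note that a block of $Y$ lies above $\nu$ if and only if its Brauer correspondent does, so \eqref{num} can be checked block by block.

For alternating groups, $Y$ is an alternating or symmetric group or a double cover of one. The blockwise form of the conjecture is proved for these groups in \cite{Fong}, \cite{Nath} and \cite[5.1]{Gramain}.

Let $S$ be sporadic with $P$ abelian. By \cite{Sambale}, which extends work of Rouquier on principal blocks, every block of $Y$ with abelian defect groups is isotypic, hence perfectly isometric, to its Brauer correspondent. So Corollary~\ref{perfect} applies.

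If $S\notin\cE_\ell$ is sporadic and $P$ is not abelian, then either $(S,\ell)=(McL,5)$, or $S$ is one of $Co_2$, $Co_3$, $Ly$, $Th$, $J_4$, $\mathbb M$. These six groups have trivial multiplier and no outer automorphism, so \eqref{num} is the conjecture for $S$ itself, proved in \cite{IN}. For the Tits group only $\ell=5$ occurs. The Sylow $5$-subgroups of $McL$ and of the Tits group are trivial intersection subgroups, and the same then holds in $Y$. By \cite{AE} the blockwise form of the conjecture holds for all blocks with trivial intersection defect groups. This gives \eqref{num}.

\subsection{Exceptional Schur multipliers}\label{exc}
Among the groups of Lie type with exceptional multiplier, the order is divisible by $\ell^2$ only for $\Omega_8^+(2)$ and $G_2(4)$ with $\ell=5$, and for $F_4(2)$ and ${}^2E_6(2)$ with $\ell\in\{5,7\}$. All but the first lie in $\cE_\ell$.

\begin{prop}
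The group $S=\Omega_8^+(2)$ is IN-good for $\ell=5$.
\end{prop}

\begin{proof}
Here $d=4$ and $\bS^F$ is a Sylow $5$-subgroup of $S$. So Proposition~\ref{lie} gives the condition above the trivial character of $\Z(G)$, with $M=\NN_G(P)$.

Let $\nu\neq1$. Then $|\Out(G)_\nu|=2$. In Lemma~\ref{two} we can take for $A$ the Weyl group of type $\mathsf E_8$ and for $\ov G$ its rotation subgroup. The set $\Irr_{5'}(A\mid\nu)$ has twenty elements, see \cite[Appendix C]{GP}. There are eight pairs exchanged by the sign character, of degrees
\[8,\ 56,\ 112,\ 448,\ 1008,\ 1296,\ 4096,\ 4536,\]
and four characters fixed by it, of degrees $448$, $1344$, $2016$, $7168$. The numbers of degrees congruent to $\pm1$ and to $\pm2$ are therefore $(10,10)$ for $A$, and $(8,8)$ for $\ov G$.

Let $N:=\NN_A(P)$ and $Z:=\Z(A)$. In terms of complex reflection groups, $N/Z\cong P\rtimes G(4,1,2)$ and $\NN_{\ov G}(P)/Z\cong P\rtimes G(4,2,2)$. McKay's equality for $A$ and for $A/Z$ shows that $|\Irr(N\mid\nu)|=20$. The non-trivial characters of $P$ form two $N$-orbits, with cyclic stabilizers of orders $4$ and $2$ in $N/PZ$. They account for six elements of $\Irr(N\mid\nu)$. The other fourteen are characters of $N/P$, and the squares of their degrees add up to $32$. So one of them is linear, that is, $\nu$ extends to $N$.

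The degrees above $\nu$ are thus those of $N/Z$ and of $\NN_{\ov G}(P)/Z$. Writing multiplicities as exponents, these are $1^8\,2^6\,8^4\,16^2$ and $1^8\,2^2\,8^6$. We find $(10,10)$ and $(8,8)$ again, and Lemma~\ref{two} applies.
\end{proof}

\subsection{Defining characteristic}\label{defchar}
Let $G=\bG^F\leq\w G$ be as in Section~\ref{sec5}, but with $\ell=p\geq5$; this case is also considered in \cite[\S8]{S13}. We have $M:=\NN_G(P)=P\rtimes T$ and $\NN_{\w G}(P)=P\rtimes\w T$, where $\w T=\w\bT^F$ for a maximally split torus $\w\bT$ of $\w\bG$, and $T=\w T\cap G$. By \cite{S12} there is a $\Gamma$-equivariant bijection $\Omega$ satisfying Definition~\ref{iIN}(a). It preserves the lengths of $\w T$-orbits, so (b) is a consequence of the next lemma.

\begin{lem}
If $\theta\in\Irr_{p'}(G)\cup\Irr_{p'}(M)$, then $|\w T:\w T_\theta|\,\theta(1)\sim1$.
\end{lem}

\begin{proof}
Let $\theta\in\Irr_{p'}(G)$ and $\chi\in\Irr(\w G\mid\theta)$. Restriction from $\w G=G\w T$ to $G$ is multiplicity free \cite[Proposition 10]{Lu}, so $\chi(1)=|\w T:\w T_\theta|\,\theta(1)$, a number prime to $p$. As $p\geq5$, a unipotent character of degree prime to $p$ is trivial \cite[6.8]{Ma07}. Hence $\chi(1)=|\w\bG^{*F}:\Cent_{\w\bG^*}(s)^F|_{p'}$ for some semisimple $s$. This is a product of values $\Phi_i(q)$, each congruent to $\pm1$ modulo $p$.

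Now let $\theta\in\Irr_{p'}(M)$. It lies above a linear character $\phi$ of $P$ and is induced from a linear extension of $\phi$ to $PT_\phi$. That extension is fixed by $\w T_\phi$, so $\w T_\theta=T\w T_\phi$. Therefore
\[|\w T:\w T_\theta|\,\theta(1)=|\w T:T\w T_\phi|\,|T:T_\phi|=|\w T:\w T_\phi|.\]
By \cite[Lemma 7]{Howlett}, $P/[P,P]\cong\prod_\omega\FF_{q^{|\omega|}}$, where $\omega$ runs over the $F$-orbits of simple roots. The group $\w T$ acts through a morphism to $\prod_\omega\FF_{q^{|\omega|}}^\times$. This morphism is onto by Lang's theorem, since $\Z(\w\bG)$ is connected. So $|\w T:\w T_\phi|$ is a product of factors $q^{|\omega|}-1$.
\end{proof}

\subsection{End of the proof}
By Sections \ref{cyclic}--\ref{defchar}, we may assume that $S$ is of Lie type in characteristic different from $\ell$, that $G=\bG^F$ or $G={}^2F_4(q^2)$ with $q^2\geq8$, and that $P$ is not cyclic. Then Proposition~\ref{lie} applies. This proves Theorem~\ref{simple}.

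The group $HS$ is a subquotient of $HN$, $Co_1$ and $\mathbb B$. Moreover $He\leq Fi_{24}'$ and $F_4(2)\leq{}^2E_6(2)$. Under the assumptions of Theorem~\ref{main}, no member of $\cE_\ell$ is therefore a subquotient of $X$. Theorem~\ref{main} follows from Theorem~\ref{simple} and Proposition~\ref{red} with $Z=1$. \qed

\subsection{The cases left open}
We end by stating exactly what has to be computed in order to remove the assumptions of Theorem~\ref{main}.

\begin{prop}\label{rest}
Let $\ell\in\{5,7\}$. The Isaacs--Navarro Conjecture for $\ell$ holds for all finite groups if and only if it holds for the finitely many groups $G/Z$ and $(G/Z)\rtimes\langle\sigma\rangle$, where $G$ is the universal covering group of a member of $\cE_\ell$, $Z\leq\Z(G)$, and $\sigma$ is a non-inner automorphism of $G$ of order $2$ stabilizing $Z$.
\end{prop}

\begin{proof}
Assume the conjecture for these groups. By Theorem~\ref{simple} and Proposition~\ref{red} it suffices to show that every $S\in\cE_\ell$ is IN-good. We take $M=\NN_G(P)$ and fix $\nu\in\Irr(\Z(G))$.

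If $S={}^2E_6(2)$ and $\nu$ has odd order, then $\nu$ is a character of the centre of $\bG^F=3.S$. Here $\bS^F$ is a Sylow $\ell$-subgroup, and Proposition~\ref{lie} applies.

In all other cases $|\Out(G)_\nu|\leq2$, and $\Aut(G)_\nu$ splits over the inner automorphisms. So the groups $Y$ of Lemma~\ref{two} can be taken from our list, and their quotients by subgroups of the cyclic group $\Z(\ov G)$ are in the list as well. M\"obius inversion over these subgroups gives the conjecture for the characters of $Y$ and $\NN_Y(P)$ that are faithful on $\Z(\ov G)$. The faithful linear characters of $\Z(\ov G)$ are Galois conjugate, so the same degrees occur above each of them. This gives \eqref{num}, and Lemma~\ref{two} concludes.
\end{proof}

\end{document}
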